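\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\TC}{\mathrm{TC}^0}
\newcommand{\NC}{\mathrm{NC}^1}
\newcommand{\LWE}{\mathsf{LWE}}
\newcommand{\GapSVP}{\mathsf{GapSVP}}
\newcommand{\SIVP}{\mathsf{SIVP}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\msb}{\operatorname{msb}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rnd}[1]{\lfloor #1\rceil}
\newcommand{\tO}{\widetilde O}

\title{Guessing the Boundary: Strong $\TC$ Pseudorandom Functions\\ from Worst-Case Lattices}
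\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how little circuit depth a pseudorandom function (PRF) needs when its security rests on standard lattice problems. Qian recently built a \emph{weak} PRF in $\TC$ from the quantum worst-case hardness of $\GapSVP$ and $\SIVP$ at approximation factor $\tO(n^{64})$. Ding, Jain, and Komargodski built a strong PRF in $\NC$ from learning with errors ($\LWE$) with modulus-to-noise ratio $n^\varepsilon$.

We construct a \emph{strong} PRF in $\TC$ from polynomially hard $\LWE$ with ratio $n^\varepsilon$, for any constant $\varepsilon>0$. The worst-case approximation factor is $n^{1+\varepsilon}$. Under quantum hardness the PRF withstands superposition queries, and classical hardness of $\GapSVP$ suffices for classical security. For weak PRFs in $\TC$ we lower the factor to $\tO(n)$.

The construction is a sequential computation in which all but logarithmically many intermediate bits can be predicted from noiseless linear algebra. A constant-depth circuit tries every value of the remaining bits and checks the trials in parallel. As applications, we obtain hardness of learning constant-depth threshold circuits with membership queries, and of learning two-hidden-layer ReLU networks from noiseless uniform examples, both at factor $n^{1+\varepsilon}$.
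\end{abstract}

\section{Introduction}

A pseudorandom function that can be computed in a circuit class is both a fast cryptographic tool and an obstacle to learning that class. For constant-depth threshold circuits, number-theoretic constructions have been known for decades, but quantum computers break their assumptions. This paper answers the following question affirmatively.

\begin{quotation}\bfseries
Does plain $\LWE$, with a fixed polynomial modulus-to-noise ratio and only polynomial hardness, give strong pseudorandom functions in $\TC$?
\end{quotation}

\paragraph{Low-depth pseudorandom functions.}
A strong PRF~\cite{GGM86} looks random to an adversary who chooses its queries adaptively. A weak PRF need only look random on uniform inputs. Naor and Reingold~\cite{NR04} placed strong PRFs in $\TC$ under factoring and Diffie--Hellman assumptions. Banerjee, Peikert, and Rosen~\cite{BPR12} did so from Ring-$\LWE$ by rounding a product of short ring elements. Their ratio is superpolynomial, so that no query lands near a rounding boundary.

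At a polynomial ratio, some queries do land there. Kim~\cite{Kim20} handled them by chaining $\LWE$ instances, each supplying the noise for the next. Ding, Jain, and Komargodski~\cite{DJK26} combined chaining with a tree whose keys shrink from level to level. They obtained strong PRFs in $\NC$ from ratio $n^\varepsilon$. Both the chain and the tree have superconstant length.

Qian~\cite{Qia26} reached constant depth by another route. The main theorem of that paper shows that a block-rounding function, learning with algebraic rounding, is a weak PRF in $\TC$. The reduction starts from quantum worst-case lattice problems at approximation factor $\tO(n^{64})$.

\paragraph{Hardness of learning.}
Weak PRFs rule out learning from random examples, and strong PRFs rule out learning with membership queries. Arunachalam, Grilo, and Sundaram~\cite{AGS21} proved hardness of quantum learning of $\TC$ with membership queries from Ring-$\LWE$. Chen, Gollakota, Klivans, and Meka~\cite{CGKM22} related noiseless learning of two-hidden-layer ReLU networks to learning with rounding. On a uniform grid, Qian~\cite{Qia26} based the hardness of that problem on lattices, again at factor $\tO(n^{64})$.

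\subsection{Our Results}

Write $\LWE_{q,\alpha}$ for decisional $\LWE$ in dimension $n$ with modulus $q$ and Gaussian noise rate $\alpha$. The modulus-to-noise ratio is $1/\alpha$. Any modulus $2\le q\le2^n$ is allowed, and ``hard'' always means hard for polynomial time.

\begin{theorem}[Main theorem]\label{thm:main}
Suppose that $\LWE_{q,\alpha}$ is hard for $\alpha=n^{-\varepsilon}$, where $\varepsilon>0$ is any constant. Then there is a strong PRF $\bits^\lambda\to\bits$ with joint key-and-input evaluation in $\TC$. Its depth is an absolute constant. If $\LWE_{q,\alpha}$ is hard for quantum algorithms, the PRF is secure against quantum superposition queries.
\end{theorem}

\begin{theorem}[Polylogarithmic ratio]\label{thm:polylog}
Suppose that $\LWE_{q,\alpha}$ is hard for $\alpha=(\log n)^{-9}$. Then:
\begin{enumerate}
\item[(i)] there is a weak PRF in $\TC$;
\item[(ii)] for every polynomial-time computable $K(\lambda)\to\infty$, there is a strong PRF with polynomial-size threshold circuits of depth $O(K(\lambda))$.
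\end{enumerate}
\end{theorem}

Longer outputs follow by using independent keys in parallel. The table lists the resulting worst-case factors (Corollary~\ref{cor:worst}).

\begin{center}
\begin{tabular}{llll}
\toprule
 & Security & Evaluation & Approximation factor\\
\midrule
\cite{BPR12} & strong & $\TC$ & superpolynomial, ideal lattices\\
\cite{DJK26} & strong & $\NC$ & $\tO(n^{1+\varepsilon})$\\
\cite{Qia26} & weak & $\TC$ & $\tO(n^{64})$\\
Theorem~\ref{thm:main} & strong & $\TC$ & $n^{1+\varepsilon}$\\
Theorem~\ref{thm:polylog}(i) & weak & $\TC$ & $\tO(n)$\\
Theorem~\ref{thm:polylog}(ii) & strong & any unbounded threshold depth & $\tO(n)$\\
\bottomrule
\end{tabular}
\end{center}

\paragraph{What remains open.}
Up to logarithms, $\tO(n)$ is the factor that Micciancio and Regev~\cite{MR07} need for one-way functions. The ideal statement is a strong PRF in $\TC$ at that factor, and we do not prove it. We come within $n^\varepsilon$ in the factor, or within an arbitrarily slowly growing function in the depth. Our functions also differ from Qian's: we make no new claim about learning with algebraic rounding, or about ordinary learning with rounding.

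\subsection{Technical Overview}

\paragraph{I. Noise is rarely needed.}
The top bit of $\ip as+e$ is pseudorandom. It depends on $e$ only if $\ip as$ lies near a rounding boundary, in which case we call the value \emph{critical}. We run $h=\Theta(\log\lambda)$ rounds with independent secrets. In each round, the critical values take their noise from the previous round's output. With overwhelming probability the whole chain has fewer than $h$ critical values. Some round then has none, and it starts a hybrid argument.

\paragraph{II. Guessing replaces waiting.}
The noncritical bits of the chain can be computed at once. There are only $2^h=\mathrm{poly}(\lambda)$ assignments to the others. Given an assignment, all rounds can be checked simultaneously. This puts the chain in $\TC$.

\paragraph{III. A cascade that is almost linear.}
A strong PRF needs a cascade of $k$ weak PRFs, each producing the key of the next, with $k$ unbounded. We use the chain only to generate noise, so that each level has the form
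\[
 w_\ell=P_\ell w_{\ell-1}+e_\ell
\]
with a binary matrix $P_\ell$ and a short vector $e_\ell$. The dimensions decrease so quickly that an error from one level, multiplied by the next matrix, is smaller than the next level's own noise. The noiseless products $P_\ell\cdots P_1w_0$ therefore predict almost every bit of every chain. The same decrease leaves only polynomially many index paths in these products. A single round of guessing and checking then evaluates the whole cascade, in depth independent of $k$.

\paragraph{IV. One function for every polynomial budget.}
For fixed $k$, all dimensions are polynomially related to $\lambda$, so the cascade has a pseudorandom truth table of length at least $\lambda^k$. An explicit expander turns this table into a function on $\bits^\lambda$ that behaves as if it were $\lambda^{\Omega(k)}$-wise independent. We take the XOR over a slowly growing range of $k$.

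\subsection{Applications and Relation to Prior Work}

\paragraph{Earlier ideas that we use.}
Chaining is due to Kim~\cite{Kim20} and was developed further in~\cite{DJK25,DJK26}. The hardness of $\LWE$ with binary public vectors is due to Boneh, Lewi, Montgomery, and Raghunathan~\cite{BLMR13}. Products of short matrices appear in~\cite{BPR12,BLMR13}. The cascade descends from~\cite{GGM86,NR99}. We take from~\cite{DJK26} the idea of shrinking its keys while invoking security only on a constant number of levels. Combining bounded-security PRFs by XOR appears in~\cite{DS15}, and obtaining limited independence from expanders is Siegel's idea~\cite{Sie04}.

\paragraph{What is new.}
In~\cite{DJK26}, shrinking keys make the depths of successive levels sum to $O(\log\lambda)$, and the levels are still evaluated in order. Here shrinking controls the error of a linear prediction. Together with guessing the critical bits, this removes the sequential evaluation of both the chains and the cascade.

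\paragraph{Learning.}
Corollary~\ref{cor:mq} gives hardness of learning with membership queries, which the weak PRF of~\cite{Qia26} does not address. Corollary~\ref{cor:relu} lowers the factor in Qian's ReLU result from $\tO(n^{64})$ to $n^{1+\varepsilon}$.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:binary} puts $\LWE$ in the form we need. Section~\ref{sec:chain} constructs the weak PRF. Sections~\ref{sec:cascade} and~\ref{sec:domain} prove the main theorem. Section~\ref{sec:apps} gives the applications. The appendices contain the deferred proofs.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. For security parameter $\lambda$, let $h$ be the least power of two with $2^h\ge\lambda$, and put
\[
 N=2^h,\qquad b=2h^5 .
\]
Then $\lambda\le N<\lambda^2$, and $1/h!$ is negligible. Throughout, $\lambda$ is sufficiently large.

\subsection{Circuits and Pseudorandomness}

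Our threshold circuits are constructible in time $\mathrm{poly}(\lambda)$ and take both the key and the argument as input. The class $\TC$ contains comparison, iterated addition (hence counting and parity), and iterated multiplication~\cite{HAB02}.

An \emph{efficient} algorithm is a polynomial-time algorithm in one fixed model: classical or quantum, uniform or nonuniform. Our results hold in each model. We write $\approx_c$ for indistinguishability by efficient algorithms. Keys are uniform.

A keyed function $f$ is a \emph{weak PRF} if $(x_i,f_\kappa(x_i))_{i\le p}\approx_c(x_i,u_i)_{i\le p}$ for every polynomial $p$, where the $x_i$ and $u_i$ are independent and uniform. It is a \emph{strong PRF} if no efficient oracle algorithm distinguishes $f_\kappa$ from a random function. In the quantum model, oracle queries may be in superposition.

\subsection{Learning with Errors}

Let $D_\alpha$ have density $\alpha^{-1}e^{-\pi x^2/\alpha^2}$ on $\mathbb R$. The functions $q(n)$ and $\alpha(n)$ are efficiently computable, and reals are given to sufficient precision.

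\begin{definition}[$\LWE$]
The problem $\LWE_{q,\alpha}$ is \emph{hard} if, for uniform $s\in\ZZ_q^n$, any polynomial number of samples
\[
 (a,\ \ip as/q+e\bmod1),\qquad a\leftarrow\ZZ_q^n,\quad e\leftarrow D_\alpha,
\]
is indistinguishable from as many uniform elements of $\ZZ_q^n\times\mathbb R/\ZZ$.
\end{definition}

Some of our reductions attack a dimension $n(\lambda)\ge\lambda^{\Omega(1)}$ that is shared by several $\lambda$. This is harmless in the uniform model too. Only $\mathrm{poly}(n)$ values of $\lambda$ give the same $n$, and an algorithm can estimate the advantage of each by sampling and use the best.

\subsection{Critical Residues}

Let $Q$ be even. For $v\in\ZZ_Q$, set $\msb(v)=1$ if $v$ has a representative in $[Q/2,Q)$, and $\msb(v)=0$ otherwise. Write $|v|$ for the least absolute value of a representative. Call $v$ \emph{$B$-critical} if $\msb(v+e)\ne\msb(v)$ for some integer $|e|\le B$. At most $4B$ residues are $B$-critical.

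\begin{lemma}[Few critical values]\label{lem:count}
Let $v_1,\dots,v_M\in\ZZ_Q$ be independent and uniform, and suppose that $\sum_i4B_i/Q\le\mu$. The probability that $v_i$ is $B_i$-critical for at least $t$ indices $i$ is at most $\mu^t/t!$.
\end{lemma}

\begin{proof}
A union bound gives $\sum_{|I|=t}\prod_{i\in I}(4B_i/Q)\le\mu^t/t!$.
\end{proof}

\section{From Gaussian $\LWE$ to Binary Linear Systems}\label{sec:binary}

\begin{definition}[Hard system]
A \emph{system} consists of an even modulus $Q$, a dimension $m$, an efficiently samplable set of rows $\mathcal A\subseteq\ZZ_Q^m$, and an efficient map $\Samp\colon\bits^b\to\ZZ\cap[-B,B]$. Let $A$ have polynomially many independent uniform rows from $\mathcal A$. Let $s\in\ZZ_Q^m$ be uniform, and let the entries of $e$ be values of $\Samp$ at independent uniform strings. The system is \emph{hard} if, for every such number of rows:
\begin{enumerate}
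\item[(U)] $As$ is at negligible statistical distance from uniform;
\item[(P)] $(A,As+e)\approx_c(A,u)$, where $u$ is uniform.
\end{enumerate}
\end{definition}

\begin{proposition}[Binary systems]\label{prop:binary}
Put $Q=2^{h^2}$. For each power of two $\alpha\in[1/N,1/(2h)]$ there is a map $\Samp_\alpha$ with bound $B=h\alpha Q$, computable in $\TC$ with size and depth bounds independent of $\alpha$, that has the following property.

Suppose that $\LWE_{q,\alpha_0}$ is hard. Let $n=n(\lambda)$ and $\alpha=\alpha(\lambda)$ be efficiently computable, with $\lambda^{\Omega(1)}\le n\le N$ and $\alpha\ge\alpha_0(n)$. Then $Q$, $m=2n^2$, $\mathcal A=\bits^m$, and $\Samp_\alpha$ form a hard system.
\end{proposition}

We call this the \emph{binary system for $(n,\alpha)$}. The number $Q$ is only a working precision, shared by all dimensions. It is unrelated to the modulus $q$ of the assumption.

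\paragraph{Proof sketch.}
Following~\cite{BLMR13}, we replace each public vector by its binary expansion. We then store the secret to $h^2$ bits, and the Gaussian noise hides the truncation. The complete proof is in Appendix~\ref{app:binary}.

\section{From Hard Systems to Weak PRFs in $\TC$}\label{sec:chain}

\subsection{The Chain}

\begin{definition}[Chain]\label{def:chain}
Fix a system and a polynomially bounded width $W\ge hb$. The key consists of $s_1,\dots,s_h\in\ZZ_Q^m$. The input consists of matrices $A_1,\dots,A_h$, each with $W$ rows from $\mathcal A$. Put $v_r=A_rs_r$ and $y_0=0^W$. For $r=1,\dots,h$, define
\[
 y_r=\msb(v_r+\eta_r)\in\bits^W,
\]
where $\msb$ acts entrywise and $\eta_r$ is chosen as follows. For $i\le h$, the $i$th $B$-critical entry of $v_r$ receives the value of $\Samp$ at the $i$th $b$-bit block of $y_{r-1}$. All other entries receive $0$. The output is $y_h$.
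\end{definition}

\begin{lemma}[Security of the chain]\label{lem:chain}
If the system is hard and $4hWB/Q\le1$, then the chain is a weak PRF. Moreover, on a random key and input, $v_1,\dots,v_h$ have fewer than $h$ critical entries in total, except with negligible probability.
\end{lemma}

\begin{proof}
The second claim follows from (U) and Lemma~\ref{lem:count}. Fix polynomially many random inputs. Let $\mathsf{Good}$ be the event that each of them has fewer than $h$ critical entries. It has overwhelming probability.

For $0\le j\le h$, Game $j$ replaces $y_j$ by a fresh uniform string, separately for each input, and runs rounds $j+1,\dots,h$ as prescribed. The distinguisher sees the inputs and the final strings $y_h$. Game $h$ is the ideal experiment.

\emph{From the real experiment to Game $0$.} On $\mathsf{Good}$, each input has a round $r$ without critical entries. That round outputs $\msb(v_r)$ whatever $y_{r-1}$ is. Hence $y_h$ does not depend on $y_0$, and the two experiments agree.

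\emph{From Game $j-1$ to Game $j$.} In Game $j-1$, the strings $y_{j-1}$ are uniform and are used only in round $j$. Fix keys and matrices satisfying $\mathsf{Good}$. Every critical entry of $v_j$ then receives its own independent sample from $\Samp$. Adding independent samples to the noncritical entries would not change their top bits. So Game $j-1$ is statistically close to the game in which
\[
 y_j=\msb(A_js_j+e),
\]
with fresh noise $e$ on every entry of every input. That game uses $s_j$ nowhere else. By (P), applied to the rows of all the matrices $A_j$, we may replace the vectors $A_js_j+e$ by uniform ones. This gives Game $j$.
\end{proof}

\subsection{Guessing and Checking}

Call $\Phi\colon\bits^M\to\bits^M$ \emph{triangular} if each output coordinate depends only on strictly earlier input coordinates. Such a map has exactly one fixed point.

\begin{lemma}[Parallel evaluation]\label{lem:guess}
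Let $M=\mathrm{poly}(\lambda)$. For each circuit input $z$, let $\Phi_z$ be triangular with fixed point $Y(z)$. Suppose that $\TC$ circuits compute:
\begin{enumerate}
\item[(a)] the map $(z,Y)\mapsto\Phi_z(Y)$;
\item[(b)] a prediction $\overline Y(z)$ and the indicator of a set $T(z)\subseteq[M]$, such that $Y(z)$ and $\overline Y(z)$ agree outside $T(z)$.
\end{enumerate}
Then a $\TC$ circuit outputs $Y(z)$ whenever $|T(z)|\le h$. Its size and depth bounds depend only on those of the given circuits.
\end{lemma}

\begin{proof}
Compute the rank of each position of $T(z)$ by counting. For each of the $N$ strings $g\in\bits^h$, form a candidate $Y^g$ from $\overline Y(z)$ by writing $g_i$ at the position of rank $i$, for $i\le h$. Test all the equations $\Phi_z(Y^g)=Y^g$ in parallel, and output the bitwise OR of the candidates that pass. Every passing candidate equals $Y(z)$. If $|T(z)|\le h$, at least one passes.
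\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}(i)]
Use the binary system for $n=\lambda$ and $\alpha=1/(8h^8)$, which is at least $(\log n)^{-9}$ for large $\lambda$. Take $W=hb=2h^6$. Then $4hWB/Q=8h^8\alpha=1$, so Lemma~\ref{lem:chain} applies.

Let $Y=(y_1,\dots,y_h)$. The map $\Phi$ recomputes each $y_r$ from $v_r$ and the candidate $y_{r-1}$. It is triangular, and it is in $\TC$ because it uses only inner products, comparisons, counting, and $\Samp_\alpha$. Predict $\msb(v_r)$ for $y_r$, and let $T$ be the set of critical positions. The circuit of Lemma~\ref{lem:guess} agrees with the chain on polynomially many random inputs, except with negligible probability. The function that it computes is therefore a weak PRF.
\end{proof}

\section{A Cascade of Unbounded Length in Constant Depth}\label{sec:cascade}

\subsection{Almost Linear Levels}

\begin{definition}[Level map]
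Fix a binary system and an output dimension $d\ge h$, and set $W=db$. The key is $w=(s_0,s_1,\dots,s_h)\in\ZZ_Q^{(h+1)m}$. The input is a matrix $S\in\bits^{d\times m}$ together with a chain input. Run the chain with key $(s_1,\dots,s_h)$, and apply $\Samp_\alpha$ to the $d$ blocks of $y_h$ to obtain $e\in[-B,B]^d$. The output is
\[
 Ss_0+e=Pw+e\in\ZZ_Q^d,\qquad P=[\,S\mid0\,].
\]
\end{definition}

\begin{lemma}\label{lem:level}
If the system is hard and $4hWB/Q\le1$, then the level map is a weak PRF.
\end{lemma}

\begin{proof}
The pair $(s_0,S)$ is independent of the chain. By Lemma~\ref{lem:chain}, we may replace the strings $y_h$ by independent uniform ones. Property (P) for the secret $s_0$ then makes the outputs uniform.
\end{proof}

Let $f_1,\dots,f_k$ be keyed functions such that the range of $f_\ell$ is the key space of $f_{\ell+1}$. Their \emph{cascade} has as its key a key $w_0$ for $f_1$ and, for each $\ell$, a table of $N$ independent uniform inputs $X_\ell[\xi]$ to $f_\ell$, indexed by $\xi\in\bits^h$. On $x=(x_1,\dots,x_k)\in\bits^{kh}$ it computes
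\[
 w_\ell=f_\ell\bigl(w_{\ell-1},X_\ell[x_\ell]\bigr),\qquad\ell=1,\dots,k .
\]

\begin{lemma}[Security of the cascade]\label{lem:cascade}
If $k$ is constant and each $f_\ell$ is a weak PRF, then the list of all $N^k$ values of $w_k$ is indistinguishable from uniform.
\end{lemma}

\begin{proof}
In Game $\ell$, the value $w_\ell$ is uniform and independent for each prefix $(x_1,\dots,x_\ell)$, and later levels run as prescribed. Game $0$ is real and Game $k$ is ideal. Game $\ell-1$ evaluates $f_\ell$ under $N^{\ell-1}$ independent keys on the same $N$ random inputs. We replace the outputs by uniform values one key at a time. Each replacement is an instance of the weak-PRF game, whose inputs serve as the table $X_\ell$.
\end{proof}

\subsection{Choosing the Dimensions}

Assume the hypothesis of Theorem~\ref{thm:main}, and fix an integer $c\ge1/\varepsilon$. Call $k\ge1$ \emph{feasible} if $(4c)^k\le\sqrt h$. For feasible $k$, put $g=\lfloor h/(4c)^k\rfloor$ and
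\[
 n_\ell=2^{g(4c)^{k+1-\ell}},\qquad m_\ell=2n_\ell^2,\qquad d_{\ell-1}=(h+1)m_\ell\qquad(1\le\ell\le k+1).
\]
Thus $n_1\le N$, $n_\ell=n_{\ell+1}^{4c}$, and $n_{k+1}\ge2^{\lfloor\sqrt h\rfloor}$. For $1\le\ell\le k$, put
\[
 \alpha_\ell=n_\ell^{-1/c}=n_{\ell+1}^{-4},\qquad B_\ell=h\alpha_\ell Q,\qquad W_\ell=d_\ell b .
\]
Let $f_\ell\colon\ZZ_Q^{d_{\ell-1}}\times\{\text{inputs}\}\to\ZZ_Q^{d_\ell}$ be the level map of the binary system for $(n_\ell,\alpha_\ell)$.

For large $\lambda$ and all feasible $k$, we have $d_\ell\le4hn_{\ell+1}^2\le n_{\ell+1}^3$ and $\alpha_\ell\in[1/N,1/(2h)]$. We also have three estimates:
\begin{align}
 \frac{2m_\ell B_{\ell-1}}{B_\ell}&=4n_{\ell+1}^{4-8c}\le1\qquad(2\le\ell\le k),\label{eq:growth}\\
 \sum_{\ell=1}^khW_\ell\cdot\frac{8B_\ell}Q&=\sum_{\ell=1}^k16h^7d_\ell\alpha_\ell\le\frac{128h^8}{n_{k+1}^2}\le1,\label{eq:flags}\\
 \prod_{\ell=0}^kd_\ell&\le n_1^{3(1+1/4+1/16+\cdots)}\le N^4.\label{eq:paths}
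\end{align}
They control the prediction error, the number of guessed bits, and the circuit size, respectively.

\subsection{Evaluating All Levels at Once}

\begin{proposition}[Pseudorandom tables in constant depth]\label{prop:table}
For each feasible $k$ there is a keyed function $G_k\colon\bits^{kh}\to\bits$ computed by threshold circuits of size $\lambda^{O(1)}$ and depth $O(1)$, with absolute implied constants. For every constant $k$, the truth table of $G_k$ is indistinguishable from uniform.
\end{proposition}

\begin{proof}
Consider the cascade of $f_1,\dots,f_k$. Given $x$, select the table entries $X_\ell[x_\ell]$, which takes constant depth. Write $P_\ell$ and $A_{\ell,r}$ for the selected matrices. Write $v_{\ell,r}$ and $y_{\ell,r}$ for the values in the chain of level $\ell$, and $e_\ell$ for its noise vector. Then
\begin{equation}\label{eq:unroll}
 w_\ell=P_\ell\cdots P_1w_0+\sum_{i=1}^\ell P_\ell\cdots P_{i+1}e_i .
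\end{equation}
Let $Y$ be the list of all bits of all the $y_{\ell,r}$ with $r\ge1$, ordered lexicographically by $(\ell,r)$. We apply Lemma~\ref{lem:guess} to $Y$.

\emph{Step 1: checking a candidate.}
From a candidate $Y$, compute every $e_\ell$ from $y_{\ell,h}$. Next compute every $w_\ell$ by~\eqref{eq:unroll}. Then compute every $v_{\ell,r}$, which is $A_{\ell,r}$ times the block $s_r$ of $w_{\ell-1}$. Finally recompute every $y_{\ell,r}$ from $v_{\ell,r}$ and the candidate $y_{\ell,r-1}$. This defines a triangular map whose fixed point is the true $Y$.

Each of the four stages treats all levels in parallel. Only the second involves products of many matrices. Expand an entry of~\eqref{eq:unroll} over index paths. By~\eqref{eq:paths}, it is a sum of at most $(k+1)N^4$ terms. Each term is an AND of matrix bits times one $h^2$-bit integer. So this stage is a single iterated addition, and the bounds on size and depth do not depend on $k$.

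\emph{Step 2: the prediction.}
Put $\overline w_\ell=P_\ell\cdots P_1w_0$. Let $\overline v_{\ell,r}$ be $A_{\ell,r}$ times the corresponding block of $\overline w_{\ell-1}$. Predict $\msb(\overline v_{\ell,r})$ for $y_{\ell,r}$. Let $T$ consist of the positions at which $\overline v_{\ell,r}$ is $2B_\ell$-critical. These objects are computed in constant depth as in Step~1.

We claim that for $1\le\ell\le k$,
\[
 \|v_{\ell,r}-\overline v_{\ell,r}\|_\infty\le B_\ell,\qquad\|w_\ell-\overline w_\ell\|_\infty\le2B_\ell .
\]
Every row of $P_\ell$ or $A_{\ell,r}$ has at most $m_\ell$ ones. By induction and~\eqref{eq:growth}, applying such a row to $w_{\ell-1}-\overline w_{\ell-1}$ gives a value of size at most $2m_\ell B_{\ell-1}\le B_\ell$. For $\ell=1$ the value is zero. Since $\|e_\ell\|_\infty\le B_\ell$, both inequalities follow.

The chain adds noise of size at most $B_\ell$ to $v_{\ell,r}$. Each bit of $y_{\ell,r}$ is therefore the top bit of a residue within $2B_\ell$ of its predicted value. Hence the prediction is correct outside $T$.

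Define $G_k$ by the following circuit. It runs the circuit of Lemma~\ref{lem:guess}, computes $w_k$ from the result by~\eqref{eq:unroll}, and outputs the top bit of the first entry. Whenever $|T|\le h$, this is the top bit of the first entry of the true $w_k$.

\emph{Step 3: few bits are guessed.}
From now on $k$ is constant. Then $n_\ell\ge\lambda^{\Omega(1)}$ and $\alpha_\ell\ge n_\ell^{-\varepsilon}$, so Proposition~\ref{prop:binary} shows that all $k$ systems are hard.

Fix $x$. The selected matrices are independent and uniform. We show by induction on $\ell$ that the tuple consisting of $\overline w_\ell$ and all $\overline v_{i,r}$ with $i\le\ell$ is statistically close to uniform. This holds for $\ell=0$. For the inductive step, we may take $\overline w_{\ell-1}$ to be uniform and independent of the earlier predicted values. Its $h+1$ blocks are multiplied by fresh independent matrices, so (U) applies to each block and proves the claim.

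By Lemma~\ref{lem:count} and~\eqref{eq:flags}, the probability that $|T|\ge h$ is negligible. The bound is the same for all $x$, and there are only $N^k=\mathrm{poly}(\lambda)$ inputs. With overwhelming probability over the key, $G_k$ thus agrees with the cascade on every input.

\emph{Step 4: security.}
Inequality~\eqref{eq:flags} gives $4hW_\ell B_\ell/Q\le1$ at each level. By Lemma~\ref{lem:level}, each $f_\ell$ is a weak PRF. Lemma~\ref{lem:cascade} and Step~3 now show that the truth table of $G_k$ is pseudorandom.
\end{proof}

\section{From Pseudorandom Tables to Strong PRFs}\label{sec:domain}

We use two published results.

\begin{theorem}[{\cite[Theorem~3.3]{GUV09}}]\label{thm:guv}
Let $\FF$ be a finite field, let $E$ be irreducible of degree $\lambda$ over $\FF$, and let $N\ge2$ and $j\ge1$ be integers. For a polynomial $f$ of degree less than $\lambda$ and $y\in\FF$, put
\[
 \Gamma_j(f,y)=\bigl(y,\ f(y),\ (f^N\bmod E)(y),\ \dots,\ (f^{N^{j-1}}\bmod E)(y)\bigr)\in\FF^{j+1}.
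\]
Every set $S$ of at most $N^j$ such polynomials satisfies
\[
 |\Gamma_j(S\times\FF)|\ge\bigl(|\FF|-(\lambda-1)(N-1)j\bigr)|S|.
\]
\end{theorem}

\begin{theorem}[\cite{Zha12}]\label{thm:zhandry}
An algorithm making $t$ quantum queries has the same output distribution for a $2t$-wise independent function as for a uniformly random function.
\end{theorem}

\begin{lemma}[Domain extension]\label{lem:domain}
Let $K(\lambda)\le h$ be efficiently computable and tend to infinity. For $k\le K(\lambda)$, let $G_k\colon\bits^{kh}\to\bits$ be keyed functions with threshold circuits of depth at most $D(\lambda)$ and size at most one fixed polynomial. Suppose that the truth table of $G_k$ is pseudorandom for every constant $k$. Then there is a strong PRF $\bits^\lambda\to\bits$ with polynomial-size threshold circuits of depth $D(\lambda)+O(1)$.
\end{lemma}

\begin{proof}
Let $\FF$ be the field with $N^3$ elements, identified with $\bits^{3h}$. Both $\FF$ and $E$ can be constructed in deterministic polynomial time~\cite{Sho90}. View $x\in\bits^\lambda$ as a polynomial with coefficients in $\bits$. With an independent key for each $j$, define
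\[
 F(x)=\bigoplus_{j\ge1:\ 3(j+1)\le K(\lambda)}\ \ \bigoplus_{y\in\FF}G_{3(j+1)}\bigl(\Gamma_j(x,y)\bigr).
\]
Since $N$ is a power of two, $x\mapsto\Gamma_j(x,y)$ is affine over $\FF_2$ for each fixed $y$, with an efficiently computable matrix. This gives the size and depth bounds.

Consider an efficient adversary making $t$ queries. Choose a constant $j$ with $N^j\ge2t$. For large $\lambda$, this $j$ occurs in the sum. Replace $G_{3(j+1)}$ by a uniformly random table $R$. The acceptance probability changes negligibly. Indeed, a distinguisher that holds the polynomially long table can sample the other keys and answer all queries, including queries in superposition.

It remains to show that $H(x)=\bigoplus_yR(\Gamma_j(x,y))$ is $N^j$-wise independent. Let $S$ be a nonempty set of at most $N^j$ inputs. We have $(\lambda-1)(N-1)j<N^3/2$. By Theorem~\ref{thm:guv}, the $N^3|S|$ pairs in $S\times\FF$ have more than $N^3|S|/2$ distinct images. Some image therefore occurs exactly once, and so $\bigoplus_{x\in S}H(x)$ is a uniform bit. As this holds for every such $S$, any $N^j$ values of $H$ are jointly uniform.

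The other summands of $F$ are independent of $R$, so the modified $F$ is also $N^j$-wise independent. By Theorem~\ref{thm:zhandry}, the adversary cannot distinguish it from a random function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:domain} to the functions of Proposition~\ref{prop:table}, with $K(\lambda)$ the largest feasible $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}(ii)]
Evaluate the weak PRF of part~(i) on polynomially many independent inputs in parallel. This gives a weak PRF in $\TC$ whose output is as long as its key. Let $G_k$ be the first output bit of the cascade of $k$ copies, evaluated level by level in depth $O(k)$. By Lemma~\ref{lem:cascade}, its truth table is pseudorandom for constant $k$. Apply Lemma~\ref{lem:domain} with $\min\{K(\lambda),h\}$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Basing the Constructions on Worst-Case Lattice Problems}

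Call a worst-case problem \emph{hard} if no efficient algorithm solves it in infinitely many dimensions. The next statement combines the reductions of Regev~\cite{Reg09} and Peikert~\cite{Pei09} with the search-to-decision reduction of Micciancio and Peikert~\cite[Theorem~3.1]{MP12}; see also~\cite[Section~2]{BLPRS13}.

\begin{theorem}\label{thm:worst}
Let $q\le2^n$ be a power of two, and let $\alpha\le(\log n)^{-2}$ satisfy $\alpha q\ge n$. There is a quantum polynomial-time reduction from $n$-dimensional $\GapSVP_\gamma$ and $\SIVP_\gamma$ to $\LWE_{q,\alpha}$, with $\gamma=\tO(n/\alpha)$. If $q\ge2^{n/2}$, there is also a classical reduction from $\GapSVP_\gamma$.
\end{theorem}

\begin{corollary}[Worst-case foundation]\label{cor:worst}
Suppose that $\GapSVP_\gamma$ or $\SIVP_\gamma$ is hard for quantum algorithms, with $\gamma=n^{1+\varepsilon}$ for some constant $\varepsilon>0$. Then there is a strong PRF in $\TC$ that is secure against superposition queries. If $\GapSVP_\gamma$ is hard for classical algorithms, there is a classically secure strong PRF in $\TC$. In both settings, a suitable $\gamma=\tO(n)$ suffices for the conclusions of Theorem~\ref{thm:polylog}.
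\end{corollary}

\begin{proof}
We may assume $\varepsilon\le1$. Apply Theorem~\ref{thm:worst} with $\alpha=n^{-\varepsilon/2}$ or $\alpha=(\log n)^{-9}$. In the quantum case, let $q$ be the least power of two with $q\ge n^2$. In the classical case, let $q=2^n$.
\end{proof}

\subsection{Learning with Membership Queries}

In both learning results, the learner may output any efficiently evaluable classical hypothesis.

\begin{corollary}\label{cor:mq}
There is an absolute constant $D$ with the following property. Under the hypothesis of Theorem~\ref{thm:main}, no efficient algorithm with membership queries learns polynomial-size depth-$D$ threshold circuits under the uniform distribution, even with expected agreement $1/2+1/\mathrm{poly}(\lambda)$. In the quantum model, the queries may be in superposition.
\end{corollary}

\begin{proof}
Run the learner on an oracle, choose a uniform $x$, and accept if the hypothesis agrees with the oracle at $x$. For the PRF, this accepts with probability $1/2+1/\mathrm{poly}(\lambda)$. For a random function, flipping its value at a uniform $x$ changes the output distribution of a $t$-query learner by $O(t2^{-\lambda/2})$ on average~\cite{BBBV97}. The test then accepts with probability negligibly close to $1/2$.
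\end{proof}

\subsection{Noiseless ReLU Networks on a Uniform Grid}

\begin{corollary}\label{cor:relu}
Let $q$ be the least power of two with $q\ge n^2$, and suppose that $\LWE_{q,\alpha}$ is hard for $\alpha=n^{-\varepsilon}$, where $0<\varepsilon\le1/2$ is constant. Then there is a Boolean weak PRF on a grid $\{0,\dots,q-1\}^{\tO(n)}$ whose members are computed by two-hidden-layer ReLU networks of polynomial size, with polynomially bounded integer weights and biases. Consequently, no efficient learner for such networks attains squared loss $1/100$ with probability $2/3$ from noiseless uniform examples.
\end{corollary}

By Theorem~\ref{thm:worst}, quantum hardness at any factor $n^{1+\Omega(1)}$ suffices.

\paragraph{Proof sketch.}
We run the chain modulo $q$. The first hidden layer tests conditions on pairs of inner products, and the second verifies guesses for the critical bits. Appendix~\ref{app:relu} gives the complete proof.

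\section*{AI Disclosure}
The results and text of this paper were produced by an AI system. The proofs have not been formally verified.

\begin{thebibliography}{BLPRS13}
\small
\bibitem[AGS21]{AGS21} S. Arunachalam, A. B. Grilo, and A. Sundaram. Quantum hardness of learning shallow classical circuits. \emph{SIAM J. Comput.}, 2021.
\bibitem[BBBV97]{BBBV97} C. Bennett, E. Bernstein, G. Brassard, and U. Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.}, 1997.
\bibitem[BLMR13]{BLMR13} D. Boneh, K. Lewi, H. Montgomery, and A. Raghunathan. Key homomorphic PRFs and their applications. \emph{CRYPTO}, 2013.
\bibitem[BLPRS13]{BLPRS13} Z. Brakerski, A. Langlois, C. Peikert, O. Regev, and D. Stehl\'e. Classical hardness of learning with errors. \emph{STOC}, 2013.
\bibitem[BPR12]{BPR12} A. Banerjee, C. Peikert, and A. Rosen. Pseudorandom functions and lattices. \emph{EUROCRYPT}, 2012.
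\bibitem[CGKM22]{CGKM22} S. Chen, A. Gollakota, A. Klivans, and R. Meka. Hardness of noise-free learning for two-hidden-layer neural networks. \emph{NeurIPS}, 2022.
\bibitem[DJK25]{DJK25} Y. Ding, A. Jain, and I. Komargodski. A new approach for LPN-based pseudorandom functions: low-depth and key-homomorphic. \emph{STOC}, 2025.
\bibitem[DJK26]{DJK26} Y. Ding, A. Jain, and I. Komargodski. Pseudorandom functions in $\NC$ from LWE/LPN/CDH (or: how to build low-depth PRFs, generically). arXiv:2608.25213, 2026.
\bibitem[DS15]{DS15} N. D\"ottling and D. Schr\"oder. Efficient pseudorandom functions via on-the-fly adaptation. \emph{CRYPTO}, 2015.
\bibitem[GGM86]{GGM86} O. Goldreich, S. Goldwasser, and S. Micali. How to construct random functions. \emph{J. ACM}, 1986.
\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 2009.
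\bibitem[HAB02]{HAB02} W. Hesse, E. Allender, and D. A. M. Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. \emph{J. Comput. Syst. Sci.}, 2002.
\bibitem[HILL99]{HILL99} J. H{\aa}stad, R. Impagliazzo, L. Levin, and M. Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.}, 1999.
\bibitem[Kim20]{Kim20} S. Kim. Key-homomorphic pseudorandom functions from LWE with small modulus. \emph{EUROCRYPT}, 2020.
\bibitem[MP12]{MP12} D. Micciancio and C. Peikert. Trapdoors for lattices: simpler, tighter, faster, smaller. \emph{EUROCRYPT}, 2012.
\bibitem[MR07]{MR07} D. Micciancio and O. Regev. Worst-case to average-case reductions based on Gaussian measures. \emph{SIAM J. Comput.}, 2007.
\bibitem[NR99]{NR99} M. Naor and O. Reingold. Synthesizers and their application to the parallel construction of pseudo-random functions. \emph{J. Comput. Syst. Sci.}, 1999.
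\bibitem[NR04]{NR04} M. Naor and O. Reingold. Number-theoretic constructions of efficient pseudo-random functions. \emph{J. ACM}, 2004.
\bibitem[Pei09]{Pei09} C. Peikert. Public-key cryptosystems from the worst-case shortest vector problem. \emph{STOC}, 2009.
\bibitem[Qia26]{Qia26} C. Qian. Information loss is all you need: $\TC$ pseudorandomness from worst-case lattices. arXiv:2611.05136, 2026.
\bibitem[Reg09]{Reg09} O. Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM}, 2009.
\bibitem[Sho90]{Sho90} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 1990.
\bibitem[Sie04]{Sie04} A. Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM J. Comput.}, 2004.
\bibitem[Zha12]{Zha12} M. Zhandry. Secure identity-based encryption in the quantum random oracle model. \emph{CRYPTO}, 2012.
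\end{thebibliography}

\appendix

\section{Bounded Sampling and the Binary Reduction}\label{app:binary}

\begin{proof}[Proof of Proposition~\ref{prop:binary}]
Put $\sigma=\alpha Q\ge2^{h^2-h}$, so that $B=h\sigma$ is a power of two and $2B\le Q$. The density $\varphi$ of $D_\sigma$ is unimodal with maximum $1/\sigma$. Hence $\int|\varphi'|=2/\sigma$, which has two consequences:
\begin{enumerate}
\item[(a)] shifting $D_\sigma$ by $\theta$ moves it by at most $|\theta|/\sigma$ in statistical distance;
\item[(b)] $\sum_{x\in\ZZ}\bigl|\varphi(x)-\Pr[\rnd{D_\sigma}=x]\bigr|\le2/\sigma$.
\end{enumerate}

\emph{The sampler.}
Split the $b$ input bits into $h^3$ trials of $2h^2$ bits each. A trial specifies a uniform integer $x\in[-B,B)$ and a uniform $h^2$-bit fraction $\rho\in[0,1)$. It accepts if $\rho<p(x)$, where $p(x)$ approximates $e^{-\pi x^2/\sigma^2}$ to within $2^{-h^2}$. The output is the first accepted $x$, or $0$ if no trial accepts.

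For $p$, use the Taylor polynomial of $z\mapsto e^{-\pi z}$ of degree $30h^2$ at $z=x^2/\sigma^2\le h^2$, with hardwired coefficients of $h^4$ fractional bits. The Taylor remainder is at most $(e\pi/30)^{30h^2}$, so this is accurate enough. Evaluation uses one iterated multiplication per term and one iterated addition. The sampler is therefore in $\TC$.

The mass of $D_\sigma$ outside $[-B+1,B-1]$ is $e^{-\Omega(h^2)}$. With (b), this shows that each trial accepts with probability at least $1/(3h)$. All trials fail with probability at most $e^{-h^2/3}$. It also shows that an accepted value is negligibly close to $\rnd{D_\sigma}$. So the same holds for the output of $\Samp_\alpha$.

\emph{Property (U).}
The difference of two distinct binary vectors has an entry $\pm1$. The maps $a\mapsto\ip as\bmod Q$ thus form a universal hash family on $\bits^m$. By the leftover hash lemma~\cite{HILL99} and a hybrid over the rows, $(s,As)$ is within $p\sqrt{Q2^{-m}}$ of uniform when $A$ has $p$ rows. This is negligible because $m\ge\lambda^{\Omega(1)}$.

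\emph{Property (P).}
Given $\LWE$ samples, first add independent Gaussian noise to raise the rate from $\alpha_0(n)$ to $\alpha$. Choose one uniform $r\in\ZZ_Q^m$ for all samples.

For a sample $(a,\beta)$, choose $\widetilde a$ uniformly among the vectors in $\{0,\dots,2^{2n}-1\}^n$ congruent to $a$ modulo $q$. Since $q\le2^n$, the vector $\widetilde a$ is within $n2^{-n}$ of uniform. Let $a'\in\bits^m$ be its binary expansion, and output
\[
 \bigl(a',\ \rnd{Q\beta}+\ip{a'}r\bmod Q\bigr).
\]
If $\beta$ is uniform, the second component is uniform and independent of $a'$.

Otherwise $\beta=\ip as/q+e\bmod1$. Let $u\in\mathbb R^m$ have entries $2^js_i/q$, so that $\ip{a'}u\equiv\ip as/q\pmod1$. Put $w=\rnd{Qu}$. The second component equals
\[
 \ip{a'}{w+r}+\rnd{Qe+\theta}\bmod Q,\qquad\theta=\ip{a'}{Qu-w},\quad|\theta|\le m/2 .
\]
The new secret $w+r$ is uniform and independent of the vectors $a'$. Conditional on $s$, $r$, and all the $a'$, the noise terms are independent. By (a), each is within $m/\sigma$ of $\rnd{D_\sigma}$, and hence is negligibly close to the output of $\Samp_\alpha$. The two cases are therefore statistically close to the two sides of (P).
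\end{proof}

\section{Proof of the ReLU Application}\label{app:relu}

\begin{proof}[Proof of Corollary~\ref{cor:relu}]
\emph{The system.}
Take $\lambda=m=n$, $Q=q$, $\mathcal A=\ZZ_q^n$, and $B=\lceil h\alpha q\rceil$. Read $U\in\bits^b$ as an integer. Let $\Samp(U)$ be a nondecreasing approximation to the quantile function of $\rnd{D_{\alpha q}}$ restricted to $[-B,B]$, with negligible statistical error.

Rounding the $\LWE$ responses to multiples of $1/q$ proves (P). Property (U) holds because $s$ has an odd entry except with probability $2^{-n}$.

Use the chain of width $W=hb$. Then $4hWB/q\le n^{-\varepsilon/2}$, so Lemma~\ref{lem:chain} applies. Put $t=\lceil\sqrt h\rceil$. By (U) and Lemma~\ref{lem:count}, there are fewer than $t$ critical entries except with negligible probability. Define $f$ to be the first bit of $y_h$ in that case, and $0$ otherwise. Then $f$ is a weak PRF on the grid of chain inputs, which has dimension $hWn=\tO(n)$.

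\emph{Certificates.}
For a critical $v$, the interval $v+[-B,B]$ contains exactly one rounding boundary. Since $\Samp$ is monotone, $\msb(v+\Samp(U))$ is determined by $v$ and by whether $U\ge\tau(v)$, for some threshold $\tau(v)\in\{0,\dots,2^b\}$.

A \emph{certificate} consists of a set $T$ of fewer than $t$ chain positions and, for each $u\in T$, a bit and an index in $[b+2]$. The set $T$ determines which block $U_u$ of the previous round is assigned to $u$. Read each bit of that block as $0$ if it belongs to $y_0$, as the listed bit if its position is in $T$, and as the top bit of the corresponding inner product otherwise. The certificate is \emph{valid} if:
\begin{enumerate}
\item[(1)] $T$ is exactly the set of critical positions;
\item[(2)] for each $u\in T$, the listed index is the most significant place at which the $(b+1)$-bit expansions of $U_u$ and $\tau(v_u)$ differ, or $b+2$ if they are equal;
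\item[(3)] for each $u\in T$, the listed bit is the value of $\msb(v_u+\Samp(U_u))$ that this index implies.
\end{enumerate}
Given the index, the outcome of the comparison can be read from $\tau(v_u)$. Validity is thus a conjunction of polylogarithmically many conditions, each involving at most two inner products.

By induction on the rounds, an input with fewer than $t$ critical entries has exactly one valid certificate, and its bits are the true ones. Other inputs have none. The number of certificates is at most $(2hW(b+2)+1)^t\le n$. Add to each conjunction the condition that the first bit of $y_h$, read by the same rule, equals $1$. Then $f$ is the sum of these conjunctions.

\emph{The network.}
Computed over the integers, the inner products lie in $[0,L)$ with $L=nq^2$. A condition on two of them, $z$ and $z'$, is a Boolean function of the integer $Lz+z'\in[0,L^2)$. For a fixed key, that integer is a linear form in the input. By linear interpolation, the condition is a constant plus a combination of at most $L^2$ units $\mathrm{ReLU}(Lz+z'-i)$, with integer coefficients of size at most two. These units form the first hidden layer.

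The conjunction of Boolean values $c_1,\dots,c_J$ equals $\mathrm{ReLU}(c_1+\dots+c_J-J+1)$. These units form the second hidden layer, and the output is their sum.

\emph{Hardness.}
Train the learner, round its prediction on one fresh example to $\bits$, and accept if the result matches the label. Squared loss at most $1/100$ implies that the rounded prediction errs with probability at most $1/25$. Real labels are therefore accepted with probability at least $\frac23\cdot\frac{24}{25}=0.64$, while uniform labels are accepted with probability $1/2$. This contradicts the weak pseudorandomness of $f$.
\end{proof}

\end{document}
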